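# On irrationality of moduli spaces of Abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal A_g$ be the moduli space of principally polarized complex Abelian varieties of dimension $g$. We prove that its degree of irrationality and its covering gonality tend to infinity with $g$. More exactly, for all large $g$,
$$
\operatorname{irr}(\mathcal A_g)\ \ge\ \operatorname{cov.gon}(\mathcal A_g)\ \ge\ \frac{g\,\log\log g}{21\,\log g}.
$$
The problem of estimating these numbers is due to Donagi. To our knowledge, the best previous lower bound was $2$. The proof counts zeros of modular forms restricted to curves. It depends on a second result: the field of Siegel modular functions of genus $g$ is generated by quotients of theta-series of even unimodular lattices of rank $O(\log g/\log\log g)$.

## 0. Introduction

The birational type of $\mathcal A_g$ is classically understood in two opposite ranges. For $g\le 5$ this variety is unirational (see [10] for the last case). For $g\ge 7$ it has general type, by Tai [25], Freitag [12] and Mumford [18]. Between them, $\mathcal A_6$ has non-negative Kodaira dimension [9].

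These results do not say how far $\mathcal A_g$ is from being rational. There are two standard ways to measure that for a variety $X$, see [5]. The *degree of irrationality* $\operatorname{irr}(X)$ is the least degree of a dominant rational map $X\dashrightarrow\mathbb P^{\dim X}$. The *covering gonality* $\operatorname{cov.gon}(X)$ is the least gonality of curves passing through a general point of $X$. One has $\operatorname{irr}(X)\ge\operatorname{cov.gon}(X)$.

Donagi posed the problem of bounding these invariants for $\mathcal A_g$ and for the moduli space $\mathcal M_g$ of curves [5, Problem 4.4]. A variety of general type has covering gonality at least $2$, and we know of no better lower bound for $\mathcal A_g$ in the literature. Agostini, Barros and Lai [2], [3] found upper bounds for moduli of K3 surfaces, hyperkähler manifolds and Abelian surfaces. In [2] they also ask, for curves and K3 surfaces, whether the invariants of the moduli spaces go to infinity. Gonality is known to grow when one fixes the moduli problem and increases a level structure, see Abramovich [1] and Brunebarbe [8]. Recently Farkas [11] proved a linear lower bound for the *genus* of a curve through a general point of $\mathcal M_g$. A lower bound for the genus does not by itself bound the gonality from below.

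In this paper we settle the question of unboundedness for $\mathcal A_g$. We prove (Main Theorem 2.1.1) that
$$
\operatorname{irr}(\mathcal A_g)\ \ge\ \operatorname{cov.gon}(\mathcal A_g)\ \ge\ \frac{g\,\log\log g}{21\,\log g}\qquad\text{for all large } g. \tag{0.1}
$$

Part of our argument resembles an idea of Gritsenko and Nikulin [15, Sect. 1.6] (see also [19]). They restrict an automorphic form to a subvariety, where its weight governs its zeros, and compare these zeros with the intersection of the subvariety with the mirrors of reflections. In their case the subvariety misses the mirrors, and the Koecher principle excludes a discriminant form on moduli of K3 surfaces of large degree. We make a similar comparison with the zeros counted. In our case the subvariety meets the mirror too often. The steps are as follows.

1) A modular form of weight $k$ has $k\ell$ zeros on a curve $C$ in the compactified $\mathcal A_g$, where $\ell$ is the Hodge degree of $C$. If $C$ moves in a covering family, its genus exceeds $(g-8)\ell/2$.

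2) Two forms $F_0,F_1$ of weight $k$ give the automorphic form
$$
\Phi(\tau,\tau')=F_0(\tau)F_1(\tau')-F_1(\tau)F_0(\tau') \tag{0.2}
$$
on $\mathcal A_g\times\mathcal A_g$. It is anti-invariant under the interchange of the factors, so it vanishes on the diagonal, which is our mirror. A map $C\to\mathbb P^1$ of degree $d$ defines a curve in $C\times C$ meeting the diagonal at all ramification points. If $\Phi$ is not zero on this curve, counting its zeros gives $d>(g-8)/2k$.

3) Thus we need forms of weight much smaller than $g$ which separate general points of $\mathcal A_g$. We take theta-series of even unimodular lattices of a small rank $N$. They satisfy evident differential equations of order $N+1$. A computation of mean values shows that, at a general point, they satisfy no other equations of this order.

4) Hence a local map preserving all quotients of these theta-series preserves the symbols of the equations. Such a map is a symplectic transformation, and it must belong to $Sp_{2g}(\mathbb Z)$.

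Steps 1) and 2) are carried out in § 1. They combine known tools: the pluricanonical forms of Tai and Mumford, and the Castelnuovo–Severi inequality. Steps 3) and 4) are the main new part, and they occupy § 2. They show (Theorem 2.1.2) that weight $O(\log g/\log\log g)$ suffices to generate the function field of $\mathcal A_g$. Some auxiliary facts on lattices and on $Sp_{2g}(\mathbb Z)$ are collected in § 3: Appendix.

We prove nothing here about $\mathcal M_g$. Our argument needs the canonical weight $g+1$ of $\mathcal A_g$ to grow, while the corresponding number for $\mathcal M_g$ is $13$. We also do not claim that the order of growth in (0.1) is the true one.

## 1. Restriction of Siegel modular forms to curves and general estimates of gonality

All varieties are irreducible and defined over $\mathbb C$.

### 1.1. Some general results on covering families of curves

Here we follow [5, § 1]. The gonality $\operatorname{gon}(C)$ of a smooth projective curve is the least degree of a non-constant map $C\to\mathbb P^1$. It does not increase when $C$ is replaced by the normalization of its image under a non-constant map.

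Let $Y$ be a smooth projective variety of dimension $n$. A *covering family* is a smooth projective family $\mathcal C\to T$ of connected curves over a smooth base of dimension $n-1$, together with a dominant morphism $\mathcal C\to Y$ which maps a general fibre $C$ birationally onto its image. The number $\operatorname{cov.gon}(Y)$ is the minimum of $\operatorname{gon}(C)$ over all covering families. It is a birational invariant.

The class $K_{\mathcal C}$ is the sum of the pull-back of $K_Y$ and the effective ramification divisor. Restricting to a general fibre $C$ of genus $p$, we get
$$
2p-2\ \ge\ K_Y\cdot C. \tag{1.1.1}
$$

### 1.2. Zeros of a modular form on a curve

Let $\mathbb H_g\subset\operatorname{Sym}_g(\mathbb C)$ be the Siegel upper half-space, $g\ge2$. Put $\Gamma_g=Sp_{2g}(\mathbb Z)$, $\mathcal A_g=\Gamma_g\backslash\mathbb H_g$ and $n=\dim\mathcal A_g=g(g+1)/2$. A modular form always means a holomorphic Siegel modular form for $\Gamma_g$.

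The Satake compactification $\mathcal A_g^*$ is a normal projective variety with an ample $\mathbb Q$-line bundle $\lambda$, the Hodge bundle. By the Koecher principle, modular forms extend to the boundary. For sufficiently divisible $k$, the forms of weight $k$ are the sections of the line bundle $k\lambda$, and they have no common zero on $\mathcal A_g^*$. See [4], [13].

We fix a smooth projective variety $Y$ with a birational morphism $Y\to\mathcal A_g^*$, and we denote the pull-back of $\lambda$ by the same letter. Below, $C$ is a general fibre of a covering family of $Y$. Its image meets any dense Zariski open subset chosen in advance. In particular, its *Hodge degree*
$$
\ell=\lambda\cdot C
$$
is positive.

**Lemma 1.2.1.** *Let $F_0,F_1$ be modular forms of weight $k$, where $F_0$ is not identically zero on $C$. Then the rational function $F_1/F_0$ on $C$ has degree at most $k\ell$.*

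*Proof.* For a sufficiently divisible $m$, the forms $F_0^m$ and $F_1^m$ restrict to sections of a line bundle of degree $mk\ell$ on $C$. So $F_0^m$ has $mk\ell$ zeros, and $(F_1/F_0)^m$ has at most that many poles. ∎

### 1.3. The product of even theta-constants and the genus of a covering curve

Let $d\tau=\bigwedge_{i\le j}d\tau_{ij}$. The *order at infinity* of a modular form is its order of vanishing in $\exp(2\pi i\tau_{gg})$. We use two known results.

(a) (Tai [25], see also [18, § 1].) Let $g\ge5$. If $F$ has weight $m(g+1)$ and order at infinity at least $m$, then $F\,(d\tau)^{\otimes m}$ extends to a holomorphic $m$-canonical form on $Y$.

(b) (See [12], [18].) For $g\ge3$, the product $\chi$ of all even theta-constants is a non-zero modular form of weight $w=2^{g-2}(2^g+1)$ and of order $b=2^{2g-5}$ at infinity. In particular, $w\le 9b$.

For $g=2$ the same product is, up to a constant, the denominator function $\Delta_5$ of [15, Sect. 2.6].

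**Proposition 1.3.1.** *If $g\ge9$, the genus $p$ of $C$ satisfies $2p-2\ge(g-8)\ell$.*

*Proof.* Let $m$ be sufficiently divisible, and put $l=m(b(g+1)-w)\ge mb(g-8)>0$. Then $s=\chi^m(d\tau)^{\otimes mb}$ is a non-zero rational section of $mbK_Y-l\lambda$. By (a) and (b), the product $sF$ is holomorphic for every modular form $F$ of weight $l$. These forms have no common zero on $Y$, so $s$ is holomorphic. The general curve $C$ does not lie in the divisor of $s$. Hence $mb\,K_Y\cdot C\ge l\ell$, and it remains to apply (1.1.1). ∎

### 1.4. The estimate of gonality

**Theorem 1.4.1.** *Let $g\ge9$. Assume that some linear system of modular forms of weight $k$ maps $\mathcal A_g$ birationally onto its image. Then a general curve $C$ of any covering family satisfies*
$$
\operatorname{gon}(C)>1+\frac{g-8}{2k},\qquad p>1+\frac{(g-8)^2}{4k^2}.
$$

*Proof.* Let $u:C\to\mathbb P^1$ have degree $d=\operatorname{gon}(C)$. By Proposition 1.3.1, $p\ge2$, so $d\ge2$.

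The linear system maps $C$ birationally onto its image. Hence it sends the $d$ distinct points of a general fibre $u^{-1}(c)$ to distinct points of the projective space. We fix such a fibre and choose $F_0,F_1$ in the system so that $f=F_1/F_0$ takes $d$ distinct values on it. By Lemma 1.2.1, the degree $a$ of $f$ satisfies
$$
d\le a\le k\ell. \tag{1.4.1}
$$

On $C\times C$, let $\Delta$ be the diagonal, and let $A$ and $B$ be fibres of the two projections. Pulling back the diagonal of $\mathbb P^1\times\mathbb P^1$ by $u\times u$ and by $f\times f$, we get effective divisors with numerical classes
$$
\Delta+Z\equiv d(A+B),\qquad \Delta+Z'\equiv a(A+B),
$$
where $Z$ and $Z'$ are effective. The second divisor is that of the form (0.2), with the fibres over the common zeros of $F_0$ and $F_1$ removed.

Every component of $Z$ maps onto the diagonal of $\mathbb P^1\times\mathbb P^1$, so it contains a point $(x,y)$ with $u(x)=u(y)=c$. Since $u$ is unramified over $c$, we have $x\ne y$, and then $f(x)\ne f(y)$. Thus $Z$ and $Z'$ have no common component, and $Z\cdot Z'\ge0$. Using $\Delta^2=2-2p$ and $Z\cdot A=Z\cdot B=d-1$, we obtain
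$$
2p-2+2d=Z\cdot\Delta\ \le\ Z\cdot(\Delta+Z')=2a(d-1). \tag{1.4.2}
$$
This is the Castelnuovo–Severi inequality for $u$ and $f$.

Proposition 1.3.1, (1.4.1) and (1.4.2) give $(g-8)\ell<2k\ell(d-1)$. This is the first inequality. The second follows from $2p-2\ge(g-8)\ell\ge(g-8)d/k$. ∎

## 2. Theta-series of small rank and the covering gonality of $\mathcal A_g$

### 2.1. The formulation of the main results

From now on, a *lattice* is a positive definite even unimodular lattice. Its rank $N$ is divisible by $8$. Let $h_N$ be the number of isometry classes of lattices of rank $N$, and let $i_N$ be the number of indecomposable ones.

For $x=(x_1,\dots,x_g)\in(\mathbb R^N)^g$, let $Q(x)=((x_i,x_j))$ be the Gram matrix, and put $|x|^2=\operatorname{tr}Q(x)$. The theta-series
$$
\theta_\Lambda(\tau)=\sum_{x\in\Lambda^g}\exp\bigl(\pi i\operatorname{tr}(Q(x)\tau)\bigr) \tag{2.1.1}
$$
of a lattice $\Lambda\subset\mathbb R^N$ is a non-zero modular form of weight $N/2$, see [13]. One has $\theta_{\Lambda\oplus M}=\theta_\Lambda\theta_M$. All the series of rank $N$ together define a rational map
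$$
\Theta_N:\mathcal A_g\dashrightarrow\mathbb P^{h_N-1}.
$$
We consider positive multiples $N$ of $8$ such that
$$
g\ge16N^2\qquad\text{and}\qquad h_N>(2g^5)^N. \tag{2.1.2}
$$

**Main Theorem 2.1.1.** *If (2.1.2) holds, then $\operatorname{cov.gon}(\mathcal A_g)>1+(g-8)/N$. For all sufficiently large $g$,*
$$
\operatorname{irr}(\mathcal A_g)\ \ge\ \operatorname{cov.gon}(\mathcal A_g)\ \ge\ \frac{g\,\log\log g}{21\,\log g}. \tag{2.1.3}
$$

It follows from Theorem 1.4.1 and the next result.

**Theorem 2.1.2.** *If (2.1.2) holds, then $\Theta_{N'}$ is birational onto its image for every $N'\ge N$ divisible by $8$. For all sufficiently large $g$, this is so whenever $N'$ is divisible by $8$ and $N'\ge21\log g/\log\log g$.*

The rank cannot be bounded independently of $g$, since birationality requires $h_{N'}>g(g+1)/2$.

**Corollary 2.1.3.** *For all sufficiently large $g$, the following hold.*

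*(i) Every variety $X$, of any dimension, with a dominant rational map to $\mathcal A_g$ has $\operatorname{irr}(X)\ge g\log\log g/(21\log g)$.*

*(ii) A general curve of any covering family of $\mathcal A_g$ has genus at least $\bigl(g\log\log g/(21\log g)\bigr)^2$.*

The first statement of Theorem 2.1.2 is proved in Sects. 2.2–2.4. Everything else is deduced from it in Sect. 2.5.

### 2.2. Mean values of theta-series

Let $L\subset\mathbb R^m$ be a lattice of rank $m$. Let $\varphi$ be a function on $(\mathbb R^m)^g$ which is a polynomial multiplied by $\exp(-\pi|x|^2)$. For $t>0$ we put
$$
\vartheta_L(\varphi)(u,t)=t^{mg/2}\sum_{x\in L^g}\varphi(tx)\exp\bigl(\pi i\operatorname{tr}(Q(x)u)\bigr). \tag{2.2.1}
$$
Since $L$ is even, this is a function of $u$ on the torus $\mathbb T=\operatorname{Sym}_g(\mathbb R)/\operatorname{Sym}_g(\mathbb Z)$. We give $\mathbb T$ total measure $1$ and write
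$$
\mathbf E(f)=\lim_{t\to0}\int_{\mathbb T}f(u,t)\,du
$$
when the limit exists. The symbols $\langle\ ,\ \rangle$ and $\|\ \|$ refer to $L^2((\mathbb R^m)^g)$.

The next lemma is an elementary counterpart of the Siegel–Weil and Rallis inner product formulas [26], [21]. We shall use it in the spirit of Rogers' method of moments [22].

**Lemma 2.2.1 (about mean values).** *Let $g\ge4m^2$ and $\eta=2^{1-g/2}$. For $\varphi,\psi$ as above, the mean value below exists, and*
$$
\Bigl|\mathbf E\bigl(\vartheta_L(\varphi)\overline{\vartheta_L(\psi)}\bigr)-\sum_{\sigma\in O(L)}\langle\varphi,\psi\circ\sigma\rangle\Bigr|\ \le\ \eta\,|O(L)|\,\|\varphi\|\,\|\psi\|. \tag{2.2.2}
$$

*Proof.* Constants in this proof may depend on $L,g,\varphi,\psi$. They do not enter the final estimate.

Different Gram matrices give different characters of $\mathbb T$. Therefore
$$
\int_{\mathbb T}\vartheta_L(\varphi)\overline{\vartheta_L(\psi)}\,du=t^{mg}\sum_{\substack{x,y\in L^g\\ Q(x)=Q(y)}}\varphi(tx)\overline{\psi(ty)}. \tag{2.2.3}
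$$
The condition $Q(x)=Q(y)$ means that $x_i\mapsto y_i$ extends to an isometry of the linear spans. In particular, $|x|=|y|$, and each summand is $O(\exp(-t^2|x|^2))$.

We shall use the following remark. Suppose that a set $\mathcal S$ of such pairs has at most $AT^e$ elements with $|x|\le T$, for every $T>0$. Then partial summation gives
$$
\sum_{(x,y)\in\mathcal S}\exp(-t^2|x|^2)\ \le\ A\,\Gamma(e/2+1)\,t^{-e}. \tag{2.2.4}
$$

*Degenerate pairs.* The pair $x=y=0$ contributes $O(t^{mg})$. Suppose that the $x_i$ span a space of dimension $\rho$ with $1\le\rho\le m-1$, and that $|x|\le T$. Then $T\ge1$.

Choose $\rho$ indices for which the $x_i$ form a basis of the span. For these indices there are $O(T^{2m\rho})$ possibilities for the vectors $x_i$ and $y_i$. Each remaining $x_i$ lies in a fixed discrete subgroup of rank $\rho$ with minimal distance at least $1$, which leaves at most $(3T)^\rho$ possibilities for it. The remaining $y_i$ are then determined.

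Thus the number of degenerate pairs with $0<|x|\le T$ is $O(T^{2m^2+(m-1)g})$. By (2.2.4), their absolute values contribute $O(t^{g-2m^2})$ to (2.2.3), and this tends to $0$.

*Non-degenerate pairs.* If the $x_i$ span $\mathbb R^m$, then $y=\sigma x$ for a unique $\sigma\in O(L\otimes\mathbb Q)$. Put
$$
L_\sigma=L\cap\sigma^{-1}L,\qquad D(\sigma)=[L:L_\sigma].
$$
For fixed $\sigma$, the tuple $x$ runs through the spanning tuples of $L_\sigma^g$. Let $S_\sigma(t)$ be their contribution to (2.2.3). Up to degenerate terms, which tend to $0$, it is a Riemann sum. Since $L_\sigma$ has covolume $D(\sigma)$,
$$
\lim_{t\to0}S_\sigma(t)=D(\sigma)^{-g}\langle\varphi,\psi\circ\sigma\rangle. \tag{2.2.5}
$$

We also need a bound uniform in $\sigma$ and $t$. If $L_\sigma^g$ contains a spanning tuple with $|x|\le T$, then $L_\sigma$ has a fundamental domain inside the ball of radius $mT$. Comparing volumes, we see that $L_\sigma$ then has $O(T^m/D(\sigma))$ vectors of length at most $T$. So for every $T>0$ the number of spanning tuples with $|x|\le T$ is $O(T^{mg}D(\sigma)^{-g})$. By (2.2.4),
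$$
S_\sigma(t)=O(D(\sigma)^{-g})\quad\text{uniformly in }\sigma\text{ and }t. \tag{2.2.6}
$$

*Summation over $\sigma$.* We have $D(\sigma)=1$ exactly when $\sigma\in O(L)$. If $D(\sigma)=D$, then $L_\sigma$ has index $D$ in both $L$ and $\sigma^{-1}L$. Hence $DL\subset\sigma^{-1}L\subset D^{-1}L$.

The group $D^{-1}L/DL$ has order $D^{2m}$, and each of its subgroups is generated by $m$ elements. So there are at most $D^{2m^2}$ possibilities for $\sigma^{-1}L$, and at most $|O(L)|D^{2m^2}$ for $\sigma$. It follows that
$$
\sum_{\sigma\notin O(L)}D(\sigma)^{-g}\ \le\ |O(L)|\sum_{D\ge2}D^{-g/2}\ \le\ \eta\,|O(L)|. \tag{2.2.7}
$$
By (2.2.6) and (2.2.7), dominated convergence allows us to sum (2.2.5) over $\sigma$. Finally, $|\langle\varphi,\psi\circ\sigma\rangle|\le\|\varphi\|\|\psi\|$, so (2.2.7) gives (2.2.2). ∎

### 2.3. Differential equations of theta-series

We identify $T\in\operatorname{Sym}_g(\mathbb C)$ with the cotangent vector $\pi i\sum_{i,j}T_{ij}\,d\tau_{ij}$ at any point of $\mathbb H_g$. A polynomial $P$ on $\operatorname{Sym}_g(\mathbb C)$ then defines a differential operator $P(\partial)$ with constant coefficients, for which
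$$
P(\partial)\exp(\pi i\operatorname{tr}(T\tau))=P(T)\exp(\pi i\operatorname{tr}(T\tau)).
$$
Let $R_\rho\subset\operatorname{Sym}_g(\mathbb C)$ be the irreducible cone of matrices of rank at most $\rho$. Let $\mathcal P$ be the space of polynomials of degree at most $N+1$, and let $I\subset\mathcal P$ be the subspace of those vanishing on $R_N$.

The subspace $I$ is graded. It contains all minors of size $N+1$, and it contains no non-zero polynomial of degree at most $1$. The Gram matrices $Q(x)$, $x\in(\mathbb R^N)^g$, are Zariski dense in $R_N$. Thus $P\in\mathcal P$ belongs to $I$ if and only if $P(Q(x))$ is identically zero.

In particular, $P(\partial)\theta_\Lambda=0$ for $P\in I$ and every $\Lambda$ of rank $N$. These are the familiar equations of singular modular forms, see [14]. We prove a pointwise converse.

**Proposition 2.3.1.** *Assume that $g\ge16N^2$ and $i_N>g^{5N}$. Then there is a dense open subset $\Omega\subset\mathbb H_g$ with the following property. If $\tau\in\Omega$, $P\in\mathcal P$, and $(P(\partial)\theta_\Lambda)(\tau)=0$ for all lattices $\Lambda$ of rank $N$, then $P\in I$.*

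*Proof.* Put $r=\dim\mathcal P/I$ and $H=i_N$. We have $r\le(n+1)^{N+1}\le g^{2N+2}$. We first check that
$$
3r^2\bigl(\eta+H^{-1}\bigr)<1,\qquad\text{where }\eta=2^{1-g/2}. \tag{2.3.1}
$$
Since $N\ge8$, we have $g\ge1024$ and $H>g^{4N+8}>6r^2$. Moreover, $4N\le\sqrt g$, so
$$
\log_2(12r^2)\le4+(\sqrt g+4)\log_2g\le g/2 .
$$
Thus $3r^2H^{-1}<1/2$ and $3r^2\eta\le1/2$, which gives (2.3.1).

Choose $P_1,\dots,P_r\in\mathcal P$ representing a basis of $\mathcal P/I$ so that the functions
$$
\varphi_a(x)=P_a(Q(x))\exp(-\pi|x|^2),\qquad a=1,\dots,r,
$$
are orthonormal in $L^2((\mathbb R^N)^g)$. These functions are invariant under the real orthogonal group $O(N)$.

Let $\Lambda_1,\dots,\Lambda_H$ represent the classes of indecomposable lattices of rank $N$. Define functions of $(u,t)$ by
$$
v_{ia}=|O(\Lambda_i)|^{-1/2}\,\vartheta_{\Lambda_i}(\varphi_a),\qquad G_{ab}=\frac1H\sum_{i=1}^Hv_{ia}\overline{v_{ib}}.
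$$
We show that the matrix $G=(G_{ab})$ is invertible for some $(u,t)$.

Lemma 2.2.1 for $L=\Lambda_i$ gives
$$
|\mathbf E(G_{ab})-\delta_{ab}|\le\eta. \tag{2.3.2}
$$
Next,
$$
|G_{ab}|^2=\frac1{H^2}\sum_{i,j}v_{ia}v_{jb}\,\overline{v_{ib}v_{ja}},\qquad
\vartheta_{\Lambda_i}(\varphi_a)\,\vartheta_{\Lambda_j}(\varphi_b)=\vartheta_{\Lambda_i\oplus\Lambda_j}(\varphi_a\otimes\varphi_b).
$$
We apply Lemma 2.2.1 to $L=\Lambda_i\oplus\Lambda_j$, of rank $2N$, and to the unit vectors $\varphi_a\otimes\varphi_b$ and $\varphi_b\otimes\varphi_a$. Their inner product is $\delta_{ab}$.

If $i\ne j$, Eichler's theorem (see § 3) gives $O(L)=O(\Lambda_i)\times O(\Lambda_j)$. This group fixes both functions. Hence
$$
\bigl|\mathbf E(v_{ia}v_{jb}\overline{v_{ib}v_{ja}})-\delta_{ab}\bigr|\le\eta .
$$
If $i=j$, then $|O(L)|=2|O(\Lambda_i)|^2$, and the same mean value is at most $2(1+\eta)\le3$ in absolute value. Therefore
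$$
\mathbf E(|G_{ab}|^2)\le\delta_{ab}+\eta+3H^{-1}. \tag{2.3.3}
$$
From (2.3.1)–(2.3.3) we get
$$
\mathbf E\Bigl(\sum_{a,b}|G_{ab}-\delta_{ab}|^2\Bigr)\le3r^2\bigl(\eta+H^{-1}\bigr)<1.
$$
So for some $(u,t)$ the matrix $G$ differs from the identity by a matrix of norm less than $1$. Then $G$ is invertible, and the matrix $(v_{ia})$ has rank $r$.

Put $\tau_0=u+it^2\,1_g$. Comparing (2.1.1) with (2.2.1), we have
$$
\vartheta_{\Lambda_i}(\varphi_a)(u,t)=t^{Ng/2}\,\bigl(P_a(t^2\partial)\theta_{\Lambda_i}\bigr)(\tau_0).
$$
Since $I$ is graded, the polynomials $P_a(t^2T)$ also represent a basis of $\mathcal P/I$. Thus the linear map
$$
\mathcal P/I\to\mathbb C^H,\qquad P\mapsto\bigl((P(\partial)\theta_{\Lambda_i})(\tau)\bigr)_{i=1,\dots,H},
$$
is injective for $\tau=\tau_0$. It depends holomorphically on $\tau$, so it is injective outside a proper analytic subset of $\mathbb H_g$. We take for $\Omega$ the complement of this subset. ∎

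### 2.4. The proof of birationality and conformal maps of the Siegel space

We use the following generalization of Liouville's theorem on conformal maps. It is the case of the Lagrangian Grassmannian in Ochiai's theorem [20]; see also [6].

**Theorem 2.4.1 ([20], [6]).** *Let $g\ge2$, and let $\phi$ be a biholomorphic map between connected open subsets of $\operatorname{Sym}_g(\mathbb C)$. Assume that at every point its differential has the form $\xi\mapsto M\xi M^{t}$ for some $M\in GL_g(\mathbb C)$. Then $\phi$ is the restriction of a fractional linear transformation from $Sp_{2g}(\mathbb C)$.*

Extending a local map because it preserves a field of cones is a standard method in the geometry of Fano manifolds, compare [16]. In our case the cones come from the equations of Sect. 2.3.

*Proof of the first statement of Theorem 2.1.2.* If $N_1\le N'$, every quotient of theta-series of rank $N_1$ is also a quotient of theta-series of rank $N'$: multiply the numerator and the denominator by a power of $\theta_{E_8}$. So it is enough to prove that $\Theta_{N_1}$ is birational for some $N_1\le N$. By Lemma 3.1, after decreasing $N$ we may assume that $g\ge16N^2$ and $i_N>g^{5N}$. Let $\Omega$ be the set from Proposition 2.3.1.

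*Step 1: a covering.* The space $I$ has no non-zero element of degree at most $1$. Hence the $1$-jets of the series $\theta_\Lambda$ span all $1$-jets at each point of $\Omega$. It follows that $\Theta_N$ is generically finite onto its image. Let $e$ be its degree.

Fix one theta-series $\theta_0$ of rank $N$. Choose a dense Zariski open subset $U\subset\mathcal A_g$ such that:

- $\theta_0$ has no zeros over $U$;
- $\Gamma_g/\{\pm1\}$ acts freely on the preimage $\widetilde U\subset\mathbb H_g$ of $U$;
- $\Theta_N:U\to W=\Theta_N(U)$ is a finite étale morphism of degree $e$ onto a smooth variety.

The set $\widetilde U$ is the complement of a proper analytic subset, so it is connected and dense in $\mathbb H_g$. The composition $q:\widetilde U\to W$ is an unramified covering.

*Step 2: the maps between its sheets are conformal.* Let $q(\tau)=q(\tau')$. There is a biholomorphic map $\phi$ from a connected neighbourhood $V$ of $\tau$ onto a neighbourhood of $\tau'$ with $\phi(\tau)=\tau'$ and $q\circ\phi=q$. This means that
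$$
\theta_\Lambda\circ\phi=c\,\theta_\Lambda\quad\text{for all }\Lambda\text{ of rank }N, \tag{2.4.1}
$$
where $c=(\theta_0\circ\phi)/\theta_0$ is holomorphic and nowhere zero.

Take $z\in V$ with $\phi(z)\in\Omega$, and let $P$ be a minor of size $N+1$. By the chain rule, there is $P'\in\mathcal P$ such that
$$
\bigl(P(\partial)(c^{-1}\cdot f\circ\phi)\bigr)(z)=\bigl(P'(\partial)f\bigr)(\phi(z))
$$
for all holomorphic germs $f$ at $\phi(z)$. The homogeneous component of $P'$ of degree $N+1$ is $c(z)^{-1}P\circ d\phi_z^*$.

For $f=\theta_\Lambda$, the left side equals $(P(\partial)\theta_\Lambda)(z)=0$, by (2.4.1). Proposition 2.3.1 now gives $P'\in I$. Since $I$ is graded, $P\circ d\phi_z^*$ vanishes on $R_N$. This holds for all minors $P$, so $d\phi_z^*(R_N)\subset R_N$. By continuity, the inclusion holds for every $z\in V$. It is an equality, because $d\phi_z^*$ is invertible and $R_N$ is irreducible.

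For $0<\rho<g$ the singular locus of $R_\rho$ is $R_{\rho-1}$. As $N<g$, the map $d\phi_z^*$ preserves $R_1$. It therefore induces an automorphism of the Veronese variety $\mathbb P(R_1)\cong\mathbb P^{g-1}$, and hence it has the form $T\mapsto M^tTM$. Then $d\phi_z(\xi)=M\xi M^t$. By Theorem 2.4.1, $\phi$ is the restriction of some $\gamma\in Sp_{2g}(\mathbb C)$, acting on the Lagrangian Grassmannian.

*Step 3: the transformation $\gamma$ is integral.* Lifting paths through the covering $q$, we can continue $\phi$ analytically along every path in $\widetilde U$, with values in $\widetilde U$. By the identity theorem, every such continuation equals $\gamma$. Thus $\gamma(\widetilde U)\subset\widetilde U$ and $q\circ\gamma=q$. The same argument applies to $\gamma^{-1}$, so $\gamma$ is a deck transformation of $q$.

In particular, $\gamma$ preserves the interior of the closure of $\widetilde U$ in the Lagrangian Grassmannian. This interior is $\mathbb H_g$, since the Cayley transform makes $\mathbb H_g$ a bounded convex domain in an affine chart. Hence $\gamma$ acts as an element of $\operatorname{Aut}(\mathbb H_g)=Sp_{2g}(\mathbb R)/\{\pm1\}$, see [24].

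The points $\tau,\tau'$ of a fibre were arbitrary, and a deck transformation is determined by the image of one point. So the deck group of $q$ is transitive on the fibres and lies in $Sp_{2g}(\mathbb R)/\{\pm1\}$. It contains $\Gamma_g/\{\pm1\}$ as a subgroup of index $e$. By Lemma 3.2, $e=1$. ∎

### 2.5. Proof of Main Theorem 2.1.1 and the choice of the rank

If (2.1.2) holds, then $\Theta_N$ is birational by Sect. 2.4. Theorem 1.4.1 with $k=N/2$ shows that a general curve $C$ of any covering family satisfies
$$
\operatorname{gon}(C)>1+\frac{g-8}{N},\qquad p>1+\frac{(g-8)^2}{N^2}. \tag{2.5.1}
$$
This gives the first statement of Main Theorem 2.1.1.

Now let $N$ be the least multiple of $8$ with $N\ge20.5\log g/\log\log g$. As $g\to\infty$, we have $N\log N=(20.5+o(1))\log g$. By (3.2),
$$
\frac{\log h_N}{N}\ \ge\ \frac{N\log N}4-O(N)=(5.125+o(1))\log g .
$$
So (2.1.2) holds for all large $g$. For large $g$ we also have
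$$
N\le\frac{21\log g}{\log\log g}\qquad\text{and}\qquad\frac{g-8}N\ge\frac{g\log\log g}{21\log g}.
$$
The first inequality completes the proof of Theorem 2.1.2. The second, together with (2.5.1), proves (2.1.3) and Corollary 2.1.3 (ii).

It remains to prove Corollary 2.1.3 (i). Let $X\dashrightarrow\mathbb P^{\dim X}$ have degree $d$. This map is étale at a general point $x\in X$. Take a general line through the image of $x$. The component of its preimage passing through $x$ has gonality at most $d$ and has a general tangent direction at $x$. So it is not contracted by $X\dashrightarrow\mathcal A_g$. The images of these curves pass through a general point of $\mathcal A_g$ and have gonality at most $d$. Hence $d\ge\operatorname{cov.gon}(\mathcal A_g)$. ∎

**Remark 2.5.1.** Condition (2.1.2) is effective. For example, (3.1) and Stirling's formula give $\log h_{256}>35000$. So (2.1.2) holds with $N=256$ for $2^{20}\le g\le10^{11}$. In this range, quotients of modular forms of weight $128$ generate the function field of $\mathcal A_g$, and $\operatorname{cov.gon}(\mathcal A_g)>g/256$.

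## 3. Appendix: On even unimodular lattices and the Siegel modular group

By Eichler's theorem [17, Ch. II, § 6], a positive definite lattice is the orthogonal sum of a uniquely determined set of indecomposable sublattices. Every automorphism permutes these summands. This gives the groups $O(\Lambda_i\oplus\Lambda_j)$ used in Sect. 2.3.

The Minkowski–Siegel mass formula [23, Ch. V] states that
$$
\sum_\Lambda\frac1{|O(\Lambda)|}=\frac{|B_{N/2}|}{N}\prod_{j=1}^{N/2-1}\frac{|B_{2j}|}{4j}. \tag{3.1}
$$
Here $\Lambda$ runs through the classes of even unimodular lattices of rank $N$, and $B_2=1/6,\ B_4=-1/30,\dots$ are the Bernoulli numbers. The left side is at most $h_N$, and $\log|B_{2j}|=2j\log j+O(j)$. Therefore
$$
\log h_N\ \ge\ \frac{N^2}4\log N-O(N^2). \tag{3.2}
$$

**Lemma 3.1.** *If $h_N>(2g^5)^N$, then $i_{N_1}>g^{5N_1}$ for some positive multiple $N_1\le N$ of $8$.*

*Proof.* Every lattice of rank $N$ is a sum of indecomposable lattices of some ranks $N_1,\dots,N_s$ with $N_1+\dots+N_s=N$. There are fewer than $2^N$ such sequences of ranks. If the conclusion were false, each sequence would account for at most $\prod_jg^{5N_j}=g^{5N}$ classes. Then $h_N\le(2g^5)^N$, a contradiction. ∎

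The last lemma is a classical maximality statement (compare [7]). We include a short proof.

**Lemma 3.2.** *If a subgroup $\Gamma'\subset Sp_{2g}(\mathbb R)$ contains $\Gamma_g$ with finite index, then $\Gamma'=\Gamma_g$.*

*Proof.* The additive span of $\Gamma_g$ is a ring. It contains the matrices
$$
\begin{pmatrix}0&S\\0&0\end{pmatrix},\qquad\begin{pmatrix}0&0\\S&0\end{pmatrix},\qquad S\in\operatorname{Sym}_g(\mathbb Z),
$$
and their products give all matrix units. So this ring is $M_{2g}(\mathbb Z)$. In the same way, any subgroup of finite index in $\Gamma_g$ spans $M_{2g}(\mathbb Q)$ over $\mathbb Q$.

Let $\gamma\in\Gamma'$. It conjugates one subgroup of finite index in $\Gamma_g$ onto another, so it normalizes $M_{2g}(\mathbb Q)$. By the Skolem–Noether theorem, $\gamma=cM$, where $c\in\mathbb R$ and $M$ is an integral matrix with coprime entries.

The additive span $\mathcal O$ of $\Gamma'$ is a ring. It is finitely generated as an Abelian group, because $\Gamma'$ is a finite union of cosets of $\Gamma_g$. Multiplying $\gamma$ on both sides by matrix units and taking integral combinations, we see that $c\cdot1_{2g}\in\mathcal O$. Hence $c$ is an algebraic integer. Since $c^{2g}\det M=1$, we get $\det M=1$ and $c=\pm1$. Thus $\gamma\in\Gamma_g$. ∎
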